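\documentclass{amsproc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{A global linearization of the elliptic Painlev\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the elliptic Painlev\'e equation is holomorphically conjugate to a linear map on an open subset of full measure of its space of initial conditions. This holds for every elliptic curve, almost every step, and all values of the other eight parameters. The equation therefore has a continuous first integral, and almost every solution is equidistributed on a five-dimensional nilmanifold. The geometric content is that Arnold's linear neighborhood of the cubic in a nine-point blow-up of the plane extends to the whole surface, apart from a compact set of measure zero. We deduce that almost every K3 surface, and almost every quartic surface, is a slab in a quotient $\C^2/\Z^3$ apart from a compact set of measure zero.
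\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The discrete Painlev\'e equations are nonautonomous birational recurrences. Sakai attached to each of them a family of rational surfaces, its spaces of initial conditions, and arranged them in a hierarchy of degenerations \cite{Sakai}. The master equation is the elliptic Painlev\'e equation. Its surfaces are the blow-ups $X$ of the plane at nine points of a smooth cubic $C$. It has Lax pairs \cite{NTY, RainsIso, Yamada}, and Ormerod and Rains showed that it is the case $m=1$ of their elliptic Garnier system \cite{OR}. Our purpose is to integrate it.

A Lax pair normally trades a nonlinear equation for monodromy data. In the elliptic case, Rains showed that the monodromy of a linear equation with nome $p$ and step $q$ is another equation of the same kind, with $p$ and $q$ interchanged \cite{RainsIso, RainsNC}. The trade thus produces a second surface as complicated as the first, and does not by itself say how a solution behaves. The solutions known in closed form, such as those lying on $C$ and the hypergeometric solutions of \cite{KMNOY}, fill proper subvarieties.

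We prove that the equation is nevertheless linear in suitable holomorphic coordinates, and that these coordinates cover almost all of the phase space. Write $p=e^{2\pi i\tau}$ and $q=e^{2\pi i\sigma}$. We assume that the group
\[
\Lambda=\Z+\Z\tau+\Z\sigma
\]
is dense in $\C$ and Diophantine, which for each $\tau$ is true for almost every $\sigma$. Theorem \ref{main} gives one holomorphic map $\Phi(\xi,w)$ such that the equation in the direction $\alpha$ of the $E_8^{(1)}$ root lattice is solved by
\begin{equation}\label{solution}
n\longmapsto \Phi\Big(\xi+n\sigma\alpha-\big(n\,\xi\cdot\alpha+\tfrac12 n^2\sigma\,\alpha\cdot\alpha\big)\delta,\; w\Big).
\end{equation}
Here $\delta$ is the null root, $\xi$ lies in a nine-dimensional affine space, and $w$ lies in a disc. On \emph{every} surface of the family, the initial values of these solutions form an open dense set of full measure. As a consequence, the equation has a continuous first integral, and it is uniquely ergodic on the level sets that fill this open set (Corollary \ref{dynamics}).

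The theorem rests on a statement about one surface. Under a Diophantine condition on the normal bundle $N$ of $C$, Arnold proved that a small neighborhood of $C$ in $X$ is a disc bundle in $N$ \cite{Arnold}; see also Ueda \cite{Ueda}. Brunella used such neighborhoods to construct metrics of semipositive Ricci curvature on $X$ \cite{Brunella}. Chen, Filip, Sun, Tosatti and Zhang have recently obtained that semipositivity with no arithmetic condition \cite{CFSTZ}. We know of no earlier determination of how far Arnold's neighborhood extends. Theorem \ref{full} says that it extends as far as volume allows: \emph{the rational surface $X$ is the union of a disc bundle over $C$ and a compact set of measure zero}.

The proof is a renormalization. The open surface $Y=X\setminus C$ has a compactification by an elliptic curve for each suitably oriented basis of $\Lambda$, and each is again a nine-point blow-up. That $Y$ has more than one algebraic structure is a discovery of Rains, who obtained it from his Riemann--Hilbert correspondence \cite{RainsNC}. The same three-period symmetry governs the elliptic gamma function \cite{FV}. We give a direct construction and put it to a new use. Arnold's theorem, applied in any one compactification, leaves out a set of controlled volume. The unit of volume, however, is the area of the boundary curve, and this can be made arbitrarily small because $\Lambda$ is dense.

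Koike and Uehara glued two surfaces $Y$ along Arnold's neighborhoods to obtain K3 surfaces containing Levi-flat tori \cite{KU, KU2}. Lequen combined their construction with Verbitsky's ergodic methods \cite{Verbitsky} to show that almost every K3 surface contains such tori \cite{Lequen}. Theorem \ref{full} lets the neck of the gluing be arbitrarily short. We deduce that every K3 surface satisfying an explicit condition on three of its periods arises in this way, and that the neck has full measure (Theorem \ref{K3}).

The plan is as follows. In \S\ref{background} we recall the surfaces and introduce the linear model. In \S\ref{local} we prove Arnold's theorem with the estimate that we need. The renormalization is carried out in \S\ref{change}. We apply it to the elliptic Painlev\'e equation in \S\ref{painleve} and to K3 surfaces in \S\ref{k3section}.

\section{Background}\label{background}

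We write $e(t)=\exp(2\pi i t)$. Fix $\tau,\sigma\in\C$ with $\im\tau>0$, and let $E=\C/(\Z+\Z\tau)$. The two hypotheses are:
\begin{align}
\tag{$H_1$}\label{H1}&\begin{array}{p{13.5cm}}There are $0<c\leq1$ and $\mu>0$ such that $|k_0+k_1\tau+k_2\sigma|\geq c|k|^{-\mu}$ for all nonzero $k\in\Z^3$.\end{array}\\
\tag{$H_2$}\label{H2}&\begin{array}{p{13.5cm}}The group $\Lambda=\Z+\Z\tau+\Z\sigma$ is dense in $\C$.\end{array}
\end{align}
Here $|k|=\max|k_i|$, which we call the \emph{height} of $k_0+k_1\tau+k_2\sigma$. Condition \eqref{H1} is Arnold's. For each $\tau$, both conditions hold for almost every $\sigma$, and for example for $\sigma=\sqrt2+\sqrt3\,\tau$. Under these conditions every subgroup of rank two of $\Lambda$ is a lattice in $\C$. Indeed, if it lay in a real line $\ell$, the image of $\Lambda$ in $\C/\ell$ would be cyclic and so not dense.

On $\C^{10}$ we use the bilinear form $a\cdot b=a_0b_0-\sum_{i=1}^9a_ib_i$. Put
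\[
\delta=(3,1,\ldots,1),\qquad L=\{a\in\Z^{10}: a\cdot\delta=0\}.
\]
The lattice $L/\Z\delta$ is negative definite of type $E_8$. The affine Weyl group $W=W(E_8^{(1)})$ is generated by the permutations of the last nine coordinates and the reflection in $(1,1,1,1,0,\ldots,0)$. It contains the translations
\begin{equation}\label{translation}
T_\alpha\xi=\xi+(\xi\cdot\delta)\alpha-\big(\xi\cdot\alpha+\tfrac12(\xi\cdot\delta)(\alpha\cdot\alpha)\big)\delta,\qquad \alpha\in L.
\end{equation}
The group $W$ acts on
\[
V=\{\xi\in\C^{10}:\xi\cdot\delta=\sigma\}\quad\text{and}\quad A=V/(L+\tau L)=\{\xi\in E^{10}:\xi\cdot\delta=\sigma\}.
\]
Our parameter space is $P=\{x\in A: x_9=0\}\cong E^8$. We identify $P\times E$ with $A$ by $\xi=x-z\delta$.

For $x\in P$, embed $E$ in the plane by the divisor $2[0]+[x_0]$, and blow up the points $x_1,\ldots,x_9$ in turn on the successive strict transforms of $E$. The result is a surface $X=X_x$ containing an anticanonical curve $C=E$. The normal bundle of $C$ is
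\[
N=\mathcal{O}_E([\sigma]-[0])=(\C/\Z\times\C)\big/\big((z,w)\sim(z+\tau,e(\sigma)w)\big).
\]
Let $Y=X\setminus C$. There is a meromorphic $2$-form $\Omega$ on $X$ with no zeros and with a simple pole along $C$. We normalize it to have the same residue as $dz\wedge dw/(2\pi i w)$, and we measure volumes in $Y$ by $\Omega\wedge\overline\Omega$.

These surfaces form a smooth proper family $\cX\to P$ containing the divisor $\cC=P\times E=A$. The group $W$ acts birationally on $\cX$ \cite{Sakai, KMNOY}. Its generators relabel the points or apply the quadratic transformation centered at the first three, and then translate $E$ to restore $x_9=0$. Over a dense Zariski open subset of $P$, each $g\in W$ is an isomorphism of families of pairs $(X,C)$, and its restriction to $\cC$ is $\xi\mapsto g\xi$. The \emph{elliptic Painlev\'e equation} in the direction $\alpha\in L\setminus\Z\delta$ is the map $T_\alpha$ of $\cX$, and its solutions are the orbits. In \cite{OR} the same surfaces appear as eight-point blow-ups of $\mathbb{P}^1\times\mathbb{P}^1$.

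We now describe the linear model. Setting $w=e(y)$ identifies the complement of the zero section in $N$ with the group
\[
G=G(\tau,\sigma)=\C^2/\Gamma,\qquad \Gamma=\Z^2+\Z\theta,\qquad \theta=(\tau,\sigma).
\]
For $\zeta=(z,y)\in\C^2$, define real numbers $s$ and $h$ by
\[
\im\zeta=s\,\im\theta+(0,h).
\]
The real span of $\Gamma$ is $\{h=0\}$, so $h$ is a function on $G$ whose level sets are $3$-tori. The function $e^{-2\pi h}$ is a flat norm on $N$. We write $G_t=\{h>t\}\subset G$ and $N_t=G_t\cup E$, so that $N_t$ is a disc bundle. For the form $dz\wedge dy$ we have
\begin{equation}\label{slab}
\vol\{t<h<t'\}=4(t'-t)\im\tau .
\end{equation}
We only consider models for which $1,\tau,\sigma$ are independent over $\Q$. Primes will denote objects attached to a second pair $(\tau',\sigma')$.

\begin{defn}
A \emph{linearization} of $X$ is a holomorphic open embedding $N_t\to X$ that is the identity on $E$. A \emph{linear end} of $Y$ is a holomorphic open embedding $\Phi':G'_{t}\to Y$, for any model $G'$, such that the sets $\Phi'(G'_r)$ with $r>t$ have compact complements, and every compact subset of $Y$ misses one of them.
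\end{defn}

A linearization restricts to a linear end. The notion of a linear end depends only on the complex manifold $Y$.

\begin{lem}\label{rigid}
\leavevmode
\begin{enumerate}
\item Every holomorphic function on $G_t$ is constant. In particular, a linearization pulls $\Omega$ back to $dz\wedge dy$.
\item If $\Phi:G_t\to Y$ and $\Phi':G'_{t'}\to Y$ are linear ends, there is an affine isomorphism $J:G\to G'$ such that $h'\circ J$ is an increasing affine function of $h$, and $\Phi=\Phi'\circ J$ wherever both sides are defined.
\item Two linearizations of $X$ differ, near $E$, by multiplying $w$ by a constant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand the function in the exponentials $e(k_1z+k_2y)$. Invariance under $\theta$ kills every coefficient with $k_1\tau+k_2\sigma\notin\Z$, that is, every coefficient but the constant one.

(2) The map $\Phi'^{-1}\circ\Phi$ is defined on $G_r$ for large $r$. By (1) its Jacobian matrix is constant, so it is the restriction of an affine map $J:G\to G'$. The same holds for its inverse, so $J$ is an isomorphism. The linear part of $J$ takes $\Gamma$ to $\Gamma'$. Hence $h'\circ J$ is an affine function of $h$, and it tends to $+\infty$ with $h$. The common domain of $\Phi$ and $\Phi'\circ J$ is connected, so they agree on it.

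(3) Here $G'=G$, and $J$ extends to $E$ as the identity. So $J$ has a lift to $\C^2$ with first component $z$. As it preserves $dz\wedge dy$, its second component is $y+az+b$. Both $(1,a)$ and $(\tau,\sigma+a\tau)$ lie in $\Gamma$. Therefore $a\in\Z$ and $a\tau\in\Z$, which gives $a=0$.
\end{proof}

Suppose that $X$ has a linearization $\Phi$, and let $t_0$ be the infimum of those $t$ for which $\Phi$ continues to an embedding of $N_t$. By \eqref{slab}, $t_0$ is finite, since compact subsets of $Y$ have finite volume. We call the resulting embedding $N_{t_0}\to X$ the \emph{maximal linearization}. By Lemma \ref{rigid}(2),
\begin{equation}\label{contains}
\text{the image of the maximal linearization contains the image of every linear end of }Y.
\end{equation}

\section{The neighborhood of the anticanonical curve}\label{local}

The existence statement in the next theorem is due to Arnold \cite{Arnold}, and we follow his method. We include a proof because we need to know how the neighborhood depends on the constant $c$.

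\begin{thm}\label{arnold}
Let $\mathcal K$ be a compact set of pairs $(\tau,\sigma)$ with $\im\tau>0$, and let $\mu>0$. There is a constant $B$ with the following property. If $(\tau,\sigma)\in\mathcal K$ satisfies \eqref{H1} with constants $c$ and $\mu$, then every $X_x$ has a linearization $\Phi_x:N_t\to X_x$ with
\[
\vol\big(X_x\setminus\Phi_x(N_t)\big)\leq B\big(1+\log(1/c)\big).
\]
Near any point of $P$ we may take $t$ to be constant and $\Phi_x$ to depend holomorphically on $x$.
\end{thm}

\begin{proof}
The letter $B$ denotes constants, at least $1$, that depend only on $\mathcal K$ and $\mu$. By compactness it is enough to let $(\tau,\sigma,x)$ range over a small ball.

\emph{Step 1: a chart.} Take a tubular neighborhood of the family of curves $C$, and pass to the infinite cyclic cover in which $C$ becomes the cylinder $\C/\Z$. The family of cylinders is a Stein submanifold, so it has a Stein neighborhood \cite{Siu}. By Cartan's Theorem B we can extend the function $e(z)$ to this neighborhood. We can also find a function $w$ that vanishes on the cylinders and whose differential along them is the fibre coordinate of $N$. With $w=e(y)$, we obtain on each fibre a chart
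\[
\{\zeta:\ |s|\leq4,\ h\geq h_1-1\}/\Z^2,
\]
where $h_1$ is independent of the parameters. For $h_1$ large, the generator of the covering group takes the form
\[
F(\zeta)=\zeta+\theta+f(\zeta),\qquad |f|\leq Be^{-2\pi h}\qquad (|s|\leq2,\ h\geq h_1).
\]
The covering group acts properly discontinuously. After increasing $h_1$, we may therefore assume that $F^n$ moves the set
\[
Z=\{-\tfrac1{10}\leq s\leq\tfrac{11}{10},\ h\geq h_1\}
\]
off itself for all $n\geq2$. We may also assume that $F$ increases $s$ by at least $\frac9{10}$ on $Z$.

\emph{Step 2: conjugating $F$ to a translation.} Let $t\geq h_1+2$. For $\frac12\leq a\leq1$, consider the convex sets
\[
S_a=\{|s|<a,\ h>t-a\},\qquad U_a=\{-a<s<1+a,\ h>t-a\}.
\]
Suppose that $f:S_a\to\C^2$ is holomorphic and $\Z^2$-periodic, is bounded by $\epsilon$, and tends to $0$ as $h\to\infty$. Then
\[
f=\sum_{k_1\in\Z,\ k_2\geq1}f_k\,e(k_1z+k_2y).
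\]
Let $d>0$ with $a-2d\geq\frac12$. By Cauchy's estimate, the term with index $k$ is at most $B\epsilon e^{-d|k|/B}$ on $S_{a-d}$. Put $m_k=e(k_1\tau+k_2\sigma)$. Then
\[
|m_k-1|\geq B^{-1}c\,|k|^{-\mu}\max(1,|m_k|).
\]
This is clear if $|\im(k_1\tau+k_2\sigma)|\geq1$, and follows from \eqref{H1} otherwise. Every point of $U_{a-d}$ has the form $\zeta+r\theta$ with $\zeta\in S_{a-d}$ and $0\leq r\leq1$. Hence the series
\[
g=\sum_k\frac{f_k}{m_k-1}\,e(k_1z+k_2y)
\]
converges on $U_{a-d}$ and solves $g(\zeta+\theta)-g(\zeta)=f(\zeta)$. On $U_{a-d}$ it satisfies
\[
|g|\leq\eta d,\qquad |Dg|\leq\eta,\qquad\text{where }\ \eta=Bc^{-1}d^{-\mu-3}\epsilon .
\]

For $F^+=\mathrm{id}+\theta+f^+$, the relation $F\circ(\mathrm{id}+g)=(\mathrm{id}+g)\circ F^+$ reads
\[
f^+(\zeta)=\big[f(\zeta+g(\zeta))-f(\zeta)\big]-\big[g(\zeta+\theta+f^+(\zeta))-g(\zeta+\theta)\big].
\]
Assume that $\eta$ is below a suitable constant, and let $\zeta\in S_{a-2d}$. The first bracket is at most $B\eta\epsilon$, and $\epsilon\leq\eta d$. The second bracket is an $\eta$-Lipschitz function of $f^+(\zeta)$ on a ball of radius $d/B$, and vanishes at the center. The contraction principle gives a holomorphic periodic solution on $S_{a-2d}$ that is at most twice the first bracket. So $|f^+|\leq B\eta\epsilon$, and $f^+\to0$ as $h\to\infty$.

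We iterate, starting from $a=1$ and taking $d=2^{-n-3}$ at step $n\geq0$. The successive values of $\eta$ satisfy $\eta_{n+1}\leq B\eta_n^2$. Since initially $\epsilon\leq Be^{-2\pi t}$, we can make $\eta_0$ smaller than any given constant by taking
\begin{equation}\label{tchoice}
t=B+\frac1{2\pi}\log(1/c).
\end{equation}
The maps $(\mathrm{id}+g_0)\circ\cdots\circ(\mathrm{id}+g_n)$ then converge uniformly on $U_{1/2}$ to a map $\Psi$ satisfying
\begin{equation}\label{conj}
F(\Psi(\zeta))=\Psi(\zeta+\theta),\qquad \zeta\in S_{1/2}.
\end{equation}
The difference $\Psi-\mathrm{id}$ is periodic, tends to $0$ as $h\to\infty$, and is $O(\eta_0)$ together with its first derivatives. In particular $\Psi$ is injective modulo $\Z^2$. Every step is holomorphic in $x$.

\emph{Step 3: the embedding.} By \eqref{conj}, $\Psi$ descends to a holomorphic map $G_t\to X_x$. It extends to a map $\Phi_x$ on $N_t$ that is the identity on $E$. Suppose that $\zeta$ and $\zeta'$, both with $0\leq s\leq1$, have the same image. After exchanging them if necessary, $\Psi(\zeta')=F^n\Psi(\zeta)$ with $n\geq0$. Both $\Psi(\zeta)$ and $\Psi(\zeta')$ lie in $Z$, so $n\leq1$. If $n=0$, then $\zeta'=\zeta$ modulo $\Z^2$. If $n=1$, then $\zeta\in S_{1/2}$, and \eqref{conj} gives $\zeta'=\zeta+\theta$ modulo $\Z^2$. Thus $\Phi_x$ is an embedding.

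Since $\Psi$ is $C^1$-close to the identity, the image of $\Phi_x$ contains the projection of
\[
\{-\tfrac14\leq s\leq\tfrac54,\ h>t+1\}.
\]
The corresponding set with $h>h_1$ projects onto a fixed punctured neighborhood of the curves, whose complement has bounded volume. In the chart, $\Omega$ is a bounded multiple of $dz\wedge dy$. So the part with $h_1<h\leq t+1$ has volume at most $B(t+1-h_1)$, and \eqref{tchoice} gives the estimate.
\end{proof}

\section{The changes of compactification}\label{change}

From now on we assume \eqref{H1} and \eqref{H2}. By Theorem \ref{arnold}, the surface $X=X_x$ has a linearization $\Phi:N_t\to X$. The group $G$ is a $\C^*$-bundle over an elliptic curve in infinitely many ways, and each of them gives a way to close up $Y$.

\begin{lem}\label{recompactify}
Let $\lambda_1,\lambda_2,\lambda_3$ be a basis of $\Lambda$, put $\tau'=\lambda_2/\lambda_1$ and $\sigma'=\lambda_3/\lambda_1$, and suppose that $\im\tau'>0$. Then there is a surface $X'$ in the family attached to $(\tau',\sigma')$, and a biholomorphism $Y\cong X'\setminus C'$ under which
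\[
\Omega=\pm\lambda_1\Omega'.
\]
\end{lem}

\begin{proof}
The form $dz\wedge dy$ maps $\bigwedge^2\Gamma$ isomorphically onto $\Lambda$. The exterior square maps $\mathrm{GL}_3(\Z)$ onto $\mathrm{SL}_3(\Z)$. So after changing the signs of all the $\lambda_i$ if necessary, there is a basis $\gamma_1,\gamma_2,\gamma_3$ of $\Gamma$ with
\[
\gamma_1\wedge\gamma_2\mapsto\lambda_1,\qquad \gamma_3\wedge\gamma_2\mapsto\lambda_2,\qquad\gamma_1\wedge\gamma_3\mapsto\lambda_3 .
\]
Take linear coordinates $(z',y')$ in which $\gamma_1=(1,0)$ and $\gamma_2=(0,1)$. Then $\gamma_3=(\tau',\sigma')$ and $dz\wedge dy=\lambda_1\,dz'\wedge dy'$. This identifies $G$ with $G'=G(\tau',\sigma')$, and $h'$ is a nonzero multiple of $h$. Replacing each $\gamma_i$ by $-\gamma_i$ if necessary, we make the multiple positive, so that $G_t=G'_{t'}$ for some $t'$.

Glue $N'_{t'}$ to $Y$ along $G'_{t'}$ by $\Phi$. We obtain a compact complex surface $X'=Y\cup C'$, where $C'=E'$ has normal bundle $N'$. The form $\Omega'=\Omega/\lambda_1$ has no zeros, and it has a simple pole along $C'$ with the normalized residue. Thus $K_{X'}=-C'$, so $K_{X'}^2=0$ and all plurigenera vanish.

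The group $H_1(Y,\Z)$ is generated by a small loop around $C$. This loop bounds a disc in the last exceptional curve. Hence $H_1(Y,\Z)=0$ and $b_1(X')=0$. A surface with $b_1=p_g=0$ is projective, and so $X'$ is rational by Castelnuovo's criterion \cite{BHPV}.

Every $(-1)$-curve meets $C'$ transversally in one point, so contracting it leaves a smooth anticanonical curve. A minimal model of $X'$ is therefore $\mathbb P^2$, $\mathbb F_0$ or $\mathbb F_2$. In the last two cases, the blow-up of a point of the anticanonical curve dominates $\mathbb P^2$. So $X'$ is obtained from the plane by nine blow-ups on a smooth cubic. After a translation of $E'$ it belongs to the stated family.
\end{proof}

We next choose bases for which $\lambda_1$ is small, the new parameters are bounded, and little is lost in the Diophantine constant.

\begin{lem}\label{bases}
There is a sequence of bases $\lambda_1,\lambda_2,\lambda_3$ of $\Lambda$ such that
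\[
|\lambda_2/\lambda_1-2i|\leq1,\qquad|\lambda_3/\lambda_1|\leq1,\qquad |\lambda_1|^2(1+\log H)\to0,
\]
where $H$ is the largest height of the three basis elements.
\end{lem}

\begin{proof}
In this proof $B$ denotes constants depending on $\tau$ and $\sigma$. Put $b=2\mu+1$, let $Q_0$ be large, and set $Q_{j+1}=Q_j^b$. Let $\nu_j$ be an element of least modulus among the nonzero elements of $\Lambda$ of height at most $Q_j$. It is primitive. By \eqref{H1} and the pigeonhole principle,
\[
cQ_j^{-\mu}\leq|\nu_j|\leq BQ_j^{-1/2}.
\]
For $Q_0$ large this gives $|\nu_{j+1}|<|\nu_j|$, so $\nu_j$ and $\nu_{j+1}$ are independent over $\Q$.

If $\nu_j,\nu_{j+1},\nu_{j+2}$ were dependent for all large $j$, then all but finitely many $\nu_j$ would lie in one subgroup of rank two. That is impossible, because such a subgroup is a lattice and $\nu_j\to0$. So they are independent for infinitely many $j$. Fix a large such $j$.

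The group $\Lambda$ has a basis whose members are combinations of $\nu_j,\nu_{j+1},\nu_{j+2}$ with coefficients in $[0,1]$. These members have moduli at most $BQ_j^{-1/2}$ and heights at most $Q=3Q_j^{b^2}$. The map
\[
\lambda=k_0+k_1\tau+k_2\sigma\longmapsto(\lambda,k_2)
\]
embeds $\Lambda$ in $\C\times\R$ as a lattice of covolume $\im\tau$. Expanding the determinant of our basis along the last coordinate, we see that two of its members span a parallelogram in $\C$ of area at least $\im\tau/(3Q)$. Call these $\lambda_1$ and $\lambda_3$, with $|\lambda_3|\leq|\lambda_1|$, and call the remaining member $\kappa$.

By Cramer's rule, $2i\lambda_1-\kappa=r_1\lambda_1+r_3\lambda_3$ with real $r_1,r_3$ of size at most $BQ$. Let $n_1,n_3$ be the nearest integers, and put $\lambda_2=\kappa+n_1\lambda_1+n_3\lambda_3$. Then $|\lambda_2-2i\lambda_1|\leq|\lambda_1|$ and $H\leq BQ^2$. Hence $|\lambda_1|^2(1+\log H)=O(Q_j^{-1}\log Q_j)$.
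\end{proof}

\begin{thm}\label{full}
Assume \eqref{H1} and \eqref{H2}. For every $x\in P$, the image of the maximal linearization is an open dense subset of $X_x$ of full Lebesgue measure.
\end{thm}

\begin{proof}
Take a basis from Lemma \ref{bases} with $|\lambda_1|\leq1$, and let $X'$ be the surface of Lemma \ref{recompactify}. The pair $(\tau',\sigma')$ lies in the fixed compact set
\[
\mathcal K=\{|\tau'-2i|\leq1,\ |\sigma'|\leq1\}.
\]
For nonzero $k\in\Z^3$,
\[
|k_0+k_1\tau'+k_2\sigma'|\geq|k_0\lambda_1+k_1\lambda_2+k_2\lambda_3|\geq c\,(3H)^{-\mu}|k|^{-\mu}.
\]
So Theorem \ref{arnold} gives a linearization of $X'$ whose complement has volume at most $B(1+\log H)$ with respect to $\Omega'$, where $B$ does not depend on the basis. This linearization restricts to a linear end of $Y$. With respect to $\Omega=\pm\lambda_1\Omega'$, the complement of that end has volume at most
\begin{equation}\label{small}
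B|\lambda_1|^2(1+\log H).
\end{equation}
By \eqref{contains}, the same bound holds for the complement of the maximal linearization of $X$. The bound tends to zero along our sequence of bases. Since $\Omega\wedge\overline\Omega$ is a smooth positive volume form on $Y$, the complement is a null set. In particular it has no interior.
\end{proof}

We now let $x$ vary. Let $\cN$ be the normal bundle of $\cC$ in $\cX$. We regard the maximal linearization $\Phi_x$ as a map defined on a disc bundle in $\cN|_{\{x\}\times E}$, normalized to induce the identity on the normal bundle. By Lemma \ref{rigid}(3) it is then unique. Its domains, for all $x$, form the unit disc bundle $\cD$ of a norm $\|\cdot\|_*$ on $\cN$ that is flat along each curve $\{x\}\times E$. By uniqueness, the maps $\Phi_x$ and this norm are respected by isomorphisms of pairs $(X,C)$.

\begin{lem}\label{family}
The norm $\|\cdot\|_*$ is continuous, and the maps $\Phi_x$ form a holomorphic open embedding $\Phi:\cD\to\cX$.
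\end{lem}

\begin{proof}
Work near a point $x^0\in P$. By Theorem \ref{arnold}, $\Phi_x$ is holomorphic in $x$ on some fixed $N_t$. Let $N_{t(x)}$ be its maximal domain. Theorem \ref{full} and \eqref{slab} give
\[
\vol\big(X_x\setminus\Phi_x(N_{t+1})\big)=4\big(t+1-t(x)\big)\im\tau .
\]
The left side is continuous in $x$. So $t(x)$ is continuous, and hence so is the norm.

It remains to prove that $\Phi$ is holomorphic near each point $(x^0,\zeta)$ with $h(\zeta)>t(x^0)$. Choose a basis of $\Lambda$ for which \eqref{small} is less than $4(h(\zeta)-t(x^0))\im\tau$. The gluing in Lemma \ref{recompactify} produces a smooth proper holomorphic family $X'_x$ for $x$ near $x^0$. By Kodaira's stability theorem \cite{Kodaira}, the nine contractions from $X'_{x^0}$ to the plane extend to this family. Thus it is locally a holomorphic pullback of the standard family for $(\tau',\sigma')$.

Theorem \ref{arnold} now gives linear ends $\Phi'_x$ of $Y_x$ that are holomorphic in $x$, and whose complements have volume at most \eqref{small}. Write $\Phi_x=\Phi'_x\circ J_x$ as in Lemma \ref{rigid}(2). The map $J_x$ is affine, and it depends holomorphically on $x$ at points where $h$ is large, so it does so everywhere. By \eqref{slab} and the choice of basis, $J_{x^0}\zeta$ lies in the domain of $\Phi'_{x^0}$. Hence $\Phi$ is holomorphic near $(x^0,\zeta)$. Being injective, it is an open embedding.
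\end{proof}

\section{The elliptic Painlev\'e equation}\label{painleve}

We now identify $\cD$ and the action of $W$ on it. Let $\Theta$ be the line bundle on $A$ whose total space is the quotient of $V\times\C$ by
\begin{equation}\label{automorphy}
(\xi,w)\sim\big(\xi+a+\tau b,\ e(-b\cdot\xi-\tfrac12\tau\,b\cdot b)\,w\big),\qquad a,b\in L .
\end{equation}
It carries the norm
\begin{equation}\label{norm}
\|(\xi,w)\|=|w|\exp\left(-\pi\,\frac{\im\xi\cdot\im\xi}{\im\tau}\right).
\end{equation}
This norm is flat along each curve $\{x\}\times E$, because $\delta\cdot\delta=0$. The group $W$ acts isometrically on $\Theta$ by $(\xi,w)\mapsto(g\xi,w)$.

\begin{thm}\label{main}
Assume \eqref{H1} and \eqref{H2}. There is a holomorphic open embedding $\Phi$ of the disc bundle $\{\|(\xi,w)\|<1\}\subset\Theta$ into $\cX$, commuting with the projections to $P$, with the following properties.
\begin{enumerate}
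\item $\Phi(\xi,0)$ is the point $\xi$ of $\cC$.
\item The image of $\Phi$ meets every surface $X_x$ in an open dense set of full measure.
\item There is a character $\chi:W\to\{\pm1\}$, trivial on translations, such that
\[
g\,\Phi(\xi,w)=\Phi\big(g\xi,\chi(g)w\big),\qquad g\in W.
\]
\end{enumerate}
In particular, $W$ acts biholomorphically on the image of $\Phi$, and the solutions of the elliptic Painlev\'e equation that start there are given by \eqref{solution}.
\end{thm}

\begin{proof}
Let $\Phi:\cD\to\cX$ be the embedding of Lemma \ref{family}. It has properties (1) and (2). Over a dense Zariski open subset of $P$, an element $g\in W$ induces a map $g_*$ of $\cN$ covering $\xi\mapsto g\xi$. This map preserves $\|\cdot\|_*$ and satisfies $g\circ\Phi=\Phi\circ g_*$. Since the norm is continuous, Riemann's extension theorem extends $g_*$ to an isomorphism over all of $A$. Thus $W$ acts isometrically on $\cN$.

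We claim that $\cN\cong\Theta$. Let $\vartheta$ be the odd Jacobi theta function of $E$. The function $\vartheta(\xi_0)/\prod_{i=1}^9\vartheta(\xi_i)$ has the multipliers \eqref{automorphy}; no signs occur, because the coordinates of an element of $L$ have even sum. Hence
\[
\Theta=\mathcal O\Big(\{3z=x_0\}-\sum_{i=1}^9\{z=x_i\}\Big).
\]
Before the blow-ups, the normal bundle of the family of plane cubics is pulled back from the surface $E\times E$ with coordinates $(x_0,z)$. For each fixed $x_0$ it has degree $9$ and sum $3x_0$, as does the divisor $\{3z=x_0\}$. The $i$th blow-up twists it by $-\{z=x_i\}$. By the seesaw theorem, $\cN\cong\Theta\otimes x_0^*M$ for some line bundle $M$ on $E$. Both $\cN$ and $\Theta$ are invariant under the quadratic transformation, so
\[
x_0^*M\cong(2x_0-x_1-x_2-x_3)^*M\quad\text{on }P.
\]
Restricting to a curve on which $x_0,x_2,x_3$ are fixed and $x_1$ varies shows that $M$ is trivial. This proves the claim.

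As $A$ is compact and connected, the two actions of $W$ on $\cN\cong\Theta$ differ by a character $\chi$. The group $W$ is generated by mutually conjugate reflections, so $\chi$ is trivial or is the determinant. The translations are unipotent, and therefore $\chi(T_\alpha)=1$.

Finally, both $\|\cdot\|_*$ and $\|\cdot\|$ are flat along the curves $\{x\}\times E$. Their ratio is thus a continuous $W$-invariant function on $P$. The space $P$ is a torsor under $(L/\Z\delta)\otimes E$, and by \eqref{translation}, $T_\alpha$ acts on it as translation by $\sigma\alpha$. By \eqref{H2} these translations have dense orbits, so the ratio is constant. We rescale $w$ to make it $1$.
\end{proof}

Define $I:\cX\to[0,1]$ by $I(\Phi(\xi,w))=\|(\xi,w)\|$, and by $I=1$ off the image of $\Phi$. For $r<1$ the set $\{I<r\}$ is open and the set $\{I\leq r\}$ is compact, so $I$ is continuous. It vanishes exactly on $\cC$. It is real analytic on the set $\{0<I<1\}$, which has full measure in each surface.

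\begin{cor}\label{dynamics}
The function $I$ is a first integral of the elliptic Painlev\'e equation in every direction. Let $\alpha\in L\setminus\Z\delta$, and let $P_\alpha\subset P$ be the closure of an orbit of $T_\alpha$, which is a curve of genus one. For $0<r<1$, the level set $\{I=r\}$ over $P_\alpha$ is a compact five-dimensional nilmanifold on which $T_\alpha$ is minimal and uniquely ergodic.

Thus almost every solution is equidistributed in its level set, and every measurable first integral over $P_\alpha$ is almost everywhere a function of $I$.
\end{cor}

\begin{proof}
The invariance of $I$ follows from Theorem \ref{main} and continuity. Choose a basis $\beta,\delta$ of $L\cap(\Q\alpha+\Q\delta)$, so that $\alpha\equiv k\beta$ modulo $\delta$ with $k\neq0$. The part of $A$ over $P_\alpha$ is a torus $E\times E$, parameterized by $\xi=\xi^0+u\beta+v\delta$. On it, $T_\alpha$ is the skew shift
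\[
(u,v)\longmapsto\big(u+k\sigma,\ v-k(\beta\cdot\beta)u+\text{const}\big),\qquad \beta\cdot\beta<0 .
\]
This map is ergodic. Indeed, a character that involves $v$ has an infinite orbit under the linear part, and by \eqref{H2} no nontrivial character of $u$ alone is invariant.

By Theorem \ref{main}, the level set is the circle bundle of $\Theta$ over this torus. By \eqref{norm}, the curvature of its Chern connection is a nonzero constant multiple of $du\wedge d\bar u$. On the universal cover, consider the bundle automorphisms that preserve the connection and cover translations of $\C^2$. They form a two-step nilpotent Lie group that acts simply transitively and contains the covering group. Its commutator subgroup is the group of translations along the fibre. So the level set is a nilmanifold whose maximal torus factor is $E\times E$.

A lift of $T_\alpha$ normalizes this group and acts on it unipotently. By Parry's theorem \cite{Parry}, a unipotent affine map of a connected nilmanifold that is ergodic on the maximal torus factor is minimal and uniquely ergodic. The assertion about measurable first integrals then follows from Fubini's theorem.
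\end{proof}

\section{The case of K3 surfaces}\label{k3section}

Let $R$ be the negative definite lattice of type $E_8$. The second homology of a K3 surface is the orthogonal sum of two copies $R^+,R^-$ of $R$ and three hyperbolic planes. We denote standard isotropic bases of these planes by $a_i,b_i$, with $a_i\cdot b_i=1$.

\begin{thm}\label{K3}
Let $S$ be a K3 surface. Suppose that, for some such decomposition, a holomorphic $2$-form on $S$ has periods $1,\tau,\sigma$ over $a_1,a_2,a_3$, where $\im\tau>0$ and \eqref{H1} and \eqref{H2} hold. Then an open dense subset of $S$ of full measure is biholomorphic to a slab $\{0<h<h_0\}$ in $G(\tau,\sigma)$.
\end{thm}

\begin{proof}
Let $u^\pm:R^\pm\to\C$ be the periods of $S$. We first realize them on two surfaces $Y^\pm$ of our family. For any $x\in P$ there is an exact sequence
\[
0\to H_1(C,\Z)\to H_2(Y,\Z)\to C^\perp\to0,\qquad C^\perp\subset H_2(X,\Z).
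\]
The first map takes a loop to the tube over it, and the periods of $\Omega$ over tubes form the lattice $\Z+\Z\tau$. Modulo this lattice, and up to a universal sign, the period over a lift of $D\in C^\perp$ is the class of $\mathcal O(D)|_C$ in $E$ \cite{Sakai}. Write $C^\perp=\Z C\oplus R$. As $x$ ranges over $P$, every homomorphism $R\to E$ occurs. Adjusting the lifts by tubes, we obtain surfaces $Y^\pm$ and isometric embeddings $R^\pm\to H_2(Y^\pm,\Z)$ with periods exactly $u^\pm$.

We now use the gluing of Koike and Uehara \cite{KU}, applied to the maximal linearizations. After translations in $G$, these give embeddings $\Phi^\pm:G_0\to Y^\pm$. For $v\in\C^2$ with $h(v)>0$, remove $\Phi^\pm(\{h\geq h(v)\})$ from $Y^\pm$, and identify
\[
\Phi^+(\zeta)\sim\Phi^-(v-\zeta),\qquad 0<h(\zeta)<h(v).
\]
The result $S_v$ is a compact complex surface of Euler number $24$. The gluing preserves $dz\wedge dy$, so $S_v$ has a nowhere vanishing holomorphic $2$-form $\Omega_v$, and it is therefore a K3 surface \cite{BHPV}. By Theorem \ref{full}, the neck $\{0<h<h(v)\}$ has full measure in $S_v$. In particular
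\begin{equation}\label{K3vol}
\int_{S_v}\Omega_v\wedge\overline\Omega_v=4h(v)\im\tau .
\end{equation}
It suffices to show that $S\cong S_v$ for some $v$.

The $S_v$ form a smooth family over a half-space, so their homology groups are identified with each other. The lattices $R^+$, $R^-$ and $H_2(G,\Z)=\bigwedge^2\Gamma$ map to mutually orthogonal sublattices of $H_2(S_v,\Z)$, and the last is isotropic. Since $H_1(Y^\pm,\Z)=0$, the Mayer--Vietoris map $H_2(S_v,\Z)\to H_1(G,\Z)=\Gamma$ is onto. By Poincar\'e duality on the $3$-torus, $\bigwedge^2\Gamma$ is therefore embedded primitively. Let $a_1,a_2,a_3$ be its basis with periods $1,\tau,\sigma$. The orthogonal complement of $R^+\oplus R^-$ is even and unimodular of rank six, so we can complete the $a_i$ to a standard hyperbolic basis $a_i,b_i$ of it.

We have now identified $H_2(S_v,\Z)$ isometrically with $H_2(S,\Z)$. All periods agree, except possibly the periods $\eta_i(v)$ over the $b_i$. The images $\gamma_i\in\Gamma$ of the $b_i$ form a basis. We can represent $b_i$ by a chain in $Y^+$ and a chain in $Y^-$, both locally independent of $v$, joined in the neck by a flat cylinder over $\gamma_i$. Hence
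\[
\eta_i(v)=\text{const}\pm(dz\wedge dy)(\gamma_i,v).
\]
The $\gamma_i$ span $\C^2$, so $\eta$ extends to an injective affine map $\C^2\to\C^3$.

With all other periods fixed, the relation $\int\Omega\wedge\Omega=0$ says that $\eta_1+\tau\eta_2+\sigma\eta_3$ has a prescribed value. It defines an affine plane, which must be the image of $\eta$. So the periods of $S$ over the $b_i$ equal $\eta(v)$ for some $v\in\C^2$. The expression for $\int\Omega\wedge\overline\Omega$ in terms of the periods is a real affine function of $\eta$. By \eqref{K3vol} it equals $4h(v)\im\tau$ on a half-space, and hence on all of $\C^2$. It is positive for $S$, so $h(v)>0$. Thus $S_v$ exists and has the same periods as $S$. The Torelli theorem \cite{BHPV} gives $S\cong S_v$.
\end{proof}

\begin{cor}
The conclusion of Theorem \ref{K3} holds for almost every K3 surface, and for almost every polarized K3 surface of each degree $2d$. In particular it holds for almost every quartic surface in $\mathbb P^3$.
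\end{cor}

\begin{proof}
In the polarized case we may choose the marking so that the primitive polarization is $a_1+db_1$. In either case the period domain is open in an irreducible quadric. The periods over $a_1,a_2,a_3$ define a rational map from this quadric to $\mathbb P^2$. It is dominant, since the polarization condition can be solved for the period over $b_1$, and the quadratic relation for the period over $b_2$. The points $(1:\tau:\sigma)$ at which \eqref{H1} or \eqref{H2} fails form a null set, so their preimage is null. If $\im\tau<0$, we change the signs of $a_2$ and $b_2$.
\end{proof}

\section{Discussion}

For almost every step, the elliptic Painlev\'e equation is integrable in a strong dynamical sense. On an open set of full measure it is a linear map in holomorphic coordinates, and its invariant manifolds are nilmanifolds. The map $\Phi$ is constructed by a limiting process, so this does not express the solutions through classical functions.

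Three things are not covered. First, we have not described the dynamics on the compact null set $\{I=1\}$. Second, we have not treated steps that violate \eqref{H1} or \eqref{H2}. Third, the theorem concerns only the case $m=1$ of the elliptic Garnier system of \cite{OR}. For $m\geq2$, the correspondence of \cite{RainsNC} is a natural substitute for Lemma \ref{recompactify}, but one would also need an analogue of Theorem \ref{arnold} near the boundary of the moduli space.

\end{document}
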